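# Solid bricks, Pfaffian orientations, and fractional perfect matchings

Claude

*Autonomous unpublished manuscript*

**Abstract**

For which graphs is every fractional perfect matching a convex combination of perfect matchings? When does a brick have two disjoint odd circuits whose deletion leaves a graph with a perfect matching? When is the triangular prism a conformal minor of a given matching covered graph?

The first of these problems is known to reduce to the second, and so is the third, but none of them was known to lie in both NP and co-NP. We give a deterministic polynomial-time algorithm for all three. It rests on a structure theorem: a solid brick either has a Pfaffian orientation, or has an edge whose deletion creates a tight cut with both ends of that edge in a bipartite shore.

## 1. Introduction

Graphs in this paper are finite and simple. A *fractional perfect matching* assigns nonnegative weights to the edges so that the total at each vertex is one. A graph is *Birkhoff–von Neumann*, or *BvN*, if every fractional perfect matching is a convex combination of perfect matchings. Bipartite graphs have this property, and so do some others, such as $K_4$.

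A *cover* of $G$ is a spanning subgraph whose components are single edges and circuits. It is *odd* if one of its circuits is odd. The extreme fractional perfect matchings arise from covers without even circuits, by putting weight $1$ on the single edges and $1/2$ on the circuits [12]. Hence $G$ is BvN if and only if it has no odd cover.

The study of these graphs goes back to Balas [1]. Recognizing them is in co-NP, but whether it is in P, or even in NP, has remained open [2], [10], [17]. We show that it is in P.

A connected graph with at least one edge is *matching covered* if each edge belongs to a perfect matching. A *brick* is a 3-connected graph that has a perfect matching after the deletion of any two vertices. The tight cut decomposition, computable in polynomial time, splits a matching covered graph into bricks and bipartite graphs [6], [11]. (We discard parallel edges.) A brick is *solid* if it is BvN. Carvalho, Lucchesi and Murty [3] showed that this agrees with their original definition by separating cuts, and proved the following.

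**1.1.** *A matching covered graph is BvN if and only if its tight cut decomposition has at most one brick, and that brick, if present, is solid.*

They also showed that the planar solid bricks are the odd wheels [4]. Carvalho, Kothari, Wang and Lin [2] solved the recognition problem for graphs whose perfect matching polytope has diameter one.

We use the terminology of Robertson, Seymour and Thomas [16]. A subgraph $H$ of $G$ is *central* if $G\setminus V(H)$ has a perfect matching. A path is *odd* or *even* according to its number of edges. A *model* of $J$ in $G$ is a central subgraph obtained from $J$ by replacing its edges by internally disjoint odd paths. If there is one, then $G$ *contains* $J$. An orientation is *Pfaffian* if every central even circuit has an odd number of edges directed each way.

Carvalho, Lucchesi and Murty [5] proved that a solid brick with no Pfaffian orientation has $K_{3,3}$ as an "$S$-minor". Kothari, Lee, Lucchesi and Nunes da Silva [8] showed how to convert cubic $S$-minors into containments. Together these results give the following.

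**1.2.** *A solid brick with no Pfaffian orientation contains a cubic graph obtained from $K_{3,3}$ by replacing some vertices (possibly none) by triangles.*

For a stable set $Y$, let $N_G(Y)$ be its set of neighbors. An edge $f$ of a brick $G$ is a *latch* if $G\setminus f$ is matching covered and has a stable set $Y$ that contains both ends of $f$ and satisfies $|N_{G\setminus f}(Y)|=|Y|+1$. Our main results are these.

**1.3.** *Every solid brick has a Pfaffian orientation or a latch.*

**1.4.** *There is a deterministic polynomial-time algorithm that decides whether a graph is BvN, and in particular whether a brick is solid.*

Both outcomes of 1.3 are needed, because the eight-vertex Murty graph [2] is a solid brick with no Pfaffian orientation.

Theorem 1.4 also gives a polynomial-time test for whether a matching covered graph contains the triangular prism. Indeed, Kothari and Murty [9] reduced that question to bricks. Lucchesi, Carvalho, Kothari and Murty [13] showed that the bricks not containing the prism are the solid ones, the staircases of order divisible by four, the tricorn and the Petersen graph.

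Our method is the one applied to braces in [16]. There a small graph is found in a brace, a set with too few neighbors forces an augmenting path, and the path is used to reroute or enlarge the small graph. This continues until either a forbidden configuration appears or the whole graph is seen to separate. Norine and Thomas [15] developed such reroutings for bricks. Here the forbidden configuration is an odd cover, and the separation is given by a latch.

Let *Tent* be the graph obtained from $K_{3,3}$ by replacing one vertex by a triangle. After some preparation in Section 2, we prove the next two statements in Sections 3 and 4.

**1.5.** *Every solid brick that contains $K_{3,3}$ contains Tent.*

**1.6.** *Every solid brick that contains Tent has a latch.*

We deduce 1.3 in Section 5. Section 6 explains how a latch is exploited, and Section 7 gives the algorithm. The algorithm calls the solution of Pólya's problem [14], [16], and a linkage algorithm that Giannopoulou and Wiederrecht [7] derived from that solution.

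## 2. Links and models

The following facts are standard; see [12].

**2.1.** (i) *A graph has a cover if and only if $|N(I)|\ge |I|$ for every stable set $I$. This can be tested in polynomial time.*

(ii) *In a brick, $|N(I)|\ge |I|+2$ for every nonempty stable set $I$.*

(iii) *A bipartite matching covered graph has a perfect matching after the deletion of any two vertices of opposite colors. It remains matching covered when two such vertices are joined by a new odd path.*

Let $H$ be a central subgraph of $G$. A *link* of $H$ is an odd path $P$ with both ends in $H$, and with no edge or internal vertex in $H$, such that $H\cup P$ is central. Given a perfect matching $N$ of $G\setminus V(H)$, we call $P$ an *$N$-link* if $N$ includes a perfect matching of its interior.

If $G$ is a brick, then every edge outside $H$ with an end in $H$ is an end-edge of a link. To see this, compare $N$ with a perfect matching containing that edge.

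**2.2.** *Let $H$ be a central subgraph of a brick $G$, and let $N$ be a perfect matching of $G\setminus V(H)$. Let $Y$ be stable in $H$, and let $Z=N_H(Y)$ satisfy $2\le |Z|\le |Y|+1$. Then some $N$-link has one end in $Y$ and the other in $V(H)-Z$.*

*Proof.* Delete two vertices of $Z$ from $G$, and take a perfect matching $M$ of the rest. The paths of $M\triangle N$ pair up the remaining vertices of $H$. Since $|Z|-2<|Y|$, some path starts in $Y$ and ends outside $Z$. □

**2.3.** *Let $H$ be central in $G$, let $C$ be an odd circuit of $H$, and let $P$ be a link of $H$ with ends $u,v\notin V(C)$. If $H\setminus V(C)\setminus u$ and $H\setminus V(C)\setminus v$ both have perfect matchings, then $G$ has an odd cover.*

*Proof.* The symmetric difference of the two matchings includes an even path from $u$ to $v$. With $P$ it forms an odd circuit disjoint from $C$, and the remaining vertices can be perfectly matched. □

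Let $K$ be a model of a cubic graph $J$. We identify the vertices of $J$ with the *branch vertices* of $K$, and call the paths that represent edges *segments*. The *owner* of a vertex on a segment is the end of that segment at even distance from it along the segment. Thus a branch vertex owns itself.

If $v$ and $v'$ have the same owner $\alpha$, then $K[v,v']$ denotes the path between them that uses no branch vertex other than $\alpha$. This path is even.

Suppose that a link $P$ of $K$ has ends $x,y$ whose owners $\alpha,\beta$ are adjacent in $J$. Let $\sigma$ be the segment $\alpha\beta$. Put $x^*=x$ if $x$ lies on $\sigma$, and $x^*=\alpha$ otherwise; define $y^*$ similarly. To *reroute along $P$* is to add $P$ to $K$, and to delete the edges and internal vertices of the subpath of $\sigma$ between $x^*$ and $y^*$. That subpath is odd, so its interior has a perfect matching. The next statement follows directly from the construction.

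**2.4.** *Rerouting gives a model of $J$, in which $x$ takes the place of $\alpha$ if $x\notin V(\sigma)$, and $y$ takes the place of $\beta$ if $y\notin V(\sigma)$. With these identifications:*

(i) *every deleted vertex was owned by $\alpha$ or $\beta$;*

(ii) *the vertices of $P$ are owned alternately by $\alpha$ and $\beta$; and*

(iii) *the other vertices keep their owners, with the following exception and the symmetric one at $y$. If $x\notin V(\sigma)$ lies on the segment $\alpha\gamma$, then the vertices of $K[x,\alpha]$ owned by $\gamma$ pass to the third neighbor of $\alpha$.*

A *bicontraction* contracts both edges at a vertex of degree two. An odd cover of the contracted graph extends to an odd cover of the original one. Moreover, if a cubic graph can be obtained from a central subgraph of $G$ by bicontractions, then $G$ contains it [16, 4.2].

## 3. Models of $K_{3,3}$

In this section we prove 1.5. Here "model" means a model of $K_{3,3}$, with branch vertices $a_1,a_2,a_3$ of one color and $b_1,b_2,b_3$ of the other. In 3.1 and 3.2, $H$ is a bipartite matching covered graph with bipartition $(A,B)$ that contains $K_{3,3}$, models are taken in $H$, and $a_i\in A$.

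A set $U\subseteq B$ is *attached* to a model $K$ if there are disjoint even paths, one starting at each vertex of $U$, with these properties:

- each path meets $K$ only in its last vertex;
- the last vertices have distinct owners;
- the union of $K$ and the paths is central.

Paths of length zero are allowed.

**3.1.** *If $|U|\le2$ and $U$ is attached to some model, then there is a model on which the vertices of $U$ lie and have distinct owners.*

*Proof.* Choose $K$ and the paths with minimum total path length. Suppose that one of the paths has a last edge $ay$, where $y\in V(K)$. Compare a perfect matching of $H\setminus\{a,y\}$ with a perfect matching of the vertices outside $K$ and the paths.

Since $|A\cap V(K)|>|B\cap V(K)-\{y\}|$, we obtain a link from $A\cap V(K)$ to a vertex $v\in B-V(K)$ on one of the paths. Extend this link along that path to $K$, and reroute. That path can now stop at $v$. By 2.4 the end of the other path, if there is one, survives and has an owner different from that of $v$. This contradicts the minimality. □

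**3.2.** *For every $u\in B$ there is a nonempty set $Y\subseteq B-\{u\}$ with $|N_H(Y)|\le |Y|+1$ such that, for each $v\in Y$, some model contains $u$ and $v$ and gives them distinct owners.*

*Proof.* The set $\{u\}$ is attached to every model, as one sees from a perfect matching of $H\setminus\{u,a_1\}$. By 3.1 we may take a model containing $u$, say with owner $b_3$. Let $Y$ be the set of all $v\in B-\{u\}$ such that $H\setminus\{u,v,a_1,a_2\}$ has a perfect matching.

The model shows that $b_2\in Y$; let $M_0$ be a corresponding matching. Then $Y$ is the set of vertices joined to $b_2$ by even $M_0$-alternating paths in $H\setminus\{u,a_1,a_2\}$. Hence $M_0$ matches $N_H(Y)-\{a_1,a_2\}$ into $Y-\{b_2\}$. This gives the inequality.

Fix $v\in Y$ and a perfect matching $M$ of $H\setminus\{u,v,a_1,a_2\}$. Choose a model $K$ with $a_1,a_2$ among its branch vertices, and a perfect matching $N$ of $H\setminus V(K)$, with $E(K)\cup N\cup M$ minimal. In $M\triangle N$ there are disjoint even paths from $u$ and $v$ to vertices $y,y'\in B\cap V(K)$. (The path is trivial if its first vertex is already on $K$.) By 3.1 we may assume that $y$ and $y'$ have the same owner, say $b_1$.

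The path $T=K[y,y']$ has more vertices in $A$ than internal vertices in $B$. Hence some path $P$ of $M\triangle N$ joins a vertex $x\in A\cap V(T)$ to a vertex $w\in B\cap V(K)-V(T)$. It is a link, and it is disjoint from the paths starting at $u$ and $v$. Reroute along $P$, and adjust $N$ by using edges of the deleted subpath.

If $w$ was owned by $b_1$, then $a_1,a_2$ are still branch vertices. No edge has been added to $E(K)\cup N\cup M$, and the deleted edge at $x$ has left it, a contradiction.

So $w$ had another owner. By 2.4 both $y$ and $y'$ survive, and exactly one of them changes its owner. Now 3.1 applies. □

A *jump* is a link of a model whose ends have the same color and distinct owners.

**3.3.** *If some model in a solid brick $G$ has a jump, then $G$ contains Tent.*

*Proof.* Choose a model $K$ and a jump $P$ with $P$ shortest. Let $(A,B)$ be the bipartition of $K$, and let the ends $y_1,y_2\in B$ of $P$ be owned by $b_1,b_2$. By 2.2, $K\cup P$ has a link $Q$ from some $x_1\in A$ to some $x_2\notin B$.

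Suppose that $x_2$ is internal to $P$, say at even distance from $y_1$. Reroute $K$ along the union of $Q$ and the subpath of $P$ from $x_2$ to $y_1$. By 2.4 the rest of $P$ is a shorter jump. Therefore $x_2\in A$.

(1) *If $v,v'$ have the same owner, and $w\in V(K)-V(K[v,v'])$ has the opposite color, then $K\setminus V(K[v,v'])\setminus w$ has a perfect matching.*

Contracting $K[v,v']$ again gives $K_{3,3}$ with its edges replaced by odd paths. So (1) follows from 2.1(iii), and it holds for every model.

If $x_1,x_2$ have the same owner, it follows from (1) and 2.3 that $K[x_1,x_2]$ contains $y_1$ or $y_2$. Say that $x_i$ *blocks* $y_j$ if $x_i$ lies on $K[y_j,b_j]$. Then $x_1$ and $x_2$ do not block the same vertex, and if neither blocks a vertex, their owners are distinct.

In $K\cup P\cup Q$, contract into its owner each $x_i$ that blocks nothing and each $y_j$ that is not blocked. Then shorten to single edges the remaining odd paths whose internal vertices have degree two. All of this can be done by bicontractions. Up to symmetry there are five outcomes.

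(a) Nothing is blocked, and we obtain $K_{3,3}$ with the additional edges $a_1a_2$ and $b_1b_2$. The triangles $a_1a_2b_3$ and $b_1b_2a_3$ form an odd cover.

(b) The edge $b_1a_1$ is replaced by $b_1x_1y_1a_1$, and $y_1b_2$, $x_1a_2$ are added. The triangles $x_1b_1a_2$ and $y_1a_1b_2$, with the edge $a_3b_3$, form an odd cover.

(c) The edges $b_1a_1$, $b_2a_2$ are replaced by $b_1x_1y_1a_1$, $b_2x_2y_2a_2$, and $x_1x_2$, $y_1y_2$ are added. The circuits $x_1b_1a_3b_2x_2$ and $y_1a_1b_3a_2y_2$ form an odd cover.

(d) As in (c), but the second edge replaced is $b_2a_1$. The circuits $x_1b_1a_3b_2x_2$ and $y_1a_1y_2$, with the edge $a_2b_3$, form an odd cover.

(e) As in (b), but $x_1a_1$ is added in place of $x_1a_2$. Deleting $b_2a_1$ leaves Tent, with triangle $x_1y_1a_1$.

Since $G$ is solid, (e) holds. □

*Proof of 1.5.* By 3.3 we may assume that no model in $G$ has a jump. Start with a model, and add links with ends of opposite colors for as long as possible. This gives a central bipartite matching covered subgraph $H$, with bipartition $(A,B)$, every link of which has ends of the same color. Fix a perfect matching $N_0$ of $G\setminus V(H)$.

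By 2.2 some $N_0$-link has ends $u,u'\in B$. Take $Y$ as in 3.2. By 2.2 some $N_0$-link has ends $v\in Y$ and $v'\in B$. Let $K$ be a model in $H$ in which $u,v$ are owned by $b_1,b_2$. Extend $N_0$ by edges of $H$ to a perfect matching $N$ of $G\setminus V(K)$.

By 2.1(iii) there are even $N$-alternating paths in $H$ from $u'$ and from $v'$ to $B\cap V(K)$. Append them to the two links, obtaining $P_1$ and $P_2$. Each $P_i$ is either an $N$-link of $K$, or an odd circuit that meets $K$ in one vertex and is otherwise matched by $N$. In the latter case we regard that vertex as both ends. As there is no jump, both ends of $P_i$ are owned by $b_i$. Let $C_i$ be the odd circuit formed by $P_i$ and the path $K[\cdot,\cdot]$ between its ends.

The graphs $P_1$ and $P_2$ are disjoint. Otherwise we could follow $P_1$ to its first vertex on $P_2$, and continue along $P_2$ starting with the edge of $N$, and this would give a jump.

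By 2.2, $K$ has an $N$-link $Q$ with both ends in $A$. By 2.3 and claim (1) of 3.3, $Q$ meets both $C_1$ and $C_2$. Take a minimal subpath of $Q$ between $C_1$ and $C_2$. Whenever one of its ends is internal to $P_i$, extend it along $P_i$ to $K$, starting with the edge of $N$. We obtain an $N$-link $Q'$ with ends $x_1,x_2$. For each $i$, either $x_i$ is an end of $P_i$, or $x_i\in A\cap V(C_i)$ and $Q'$ is disjoint from $P_i$.

If $x_1,x_2\in B$, then $Q'$ is a jump. If $x_1\in A$ and $x_2\in B$, then rerouting along $Q'$ turns $P_1$ into a jump, by 2.4. The reverse case is symmetric. So $x_1,x_2\in A$, and they have the same owner, say $a_1$.

Thus $x_i$ lies on the segment $b_ia_1$, and exactly one end $z_i$ of $P_i$ lies between $x_i$ and $a_1$. For $i=1,2$, follow this segment from $x_i$ toward $b_i$ until it first reaches $b_i$ or an end of $P_i$. Delete the edges and internal vertices of these two odd paths from $K\cup P_1\cup P_2\cup Q'$. What remains is a model of Tent, whose triangle has branch vertices $z_1,a_1,z_2$. □

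## 4. Tent

Label Tent so that $b_1$ and $b_2$ are adjacent to each of $a_1,a_2,a_3$, each $a_j$ is adjacent to $t_j$, and $t_1t_2t_3$ is the triangle. In a model, the segments $a_jt_j$ are the *legs*, and the circuit representing the triangle is the *rim*.

*Proof of 1.6.* Let $G$ be a solid brick, and choose a model $W_0$ of Tent whose legs have minimum total length. Let $C$ be its rim.

Start with $H=W_0$, and let $A$ be the set of vertices owned by $a_1,a_2,a_3$. As long as $H$ has a link with exactly one end in $A$, add it to $H$, and add to $A$ its vertices at even distance from that end. When this process stops, $H$ is central. By 2.1(iii) the graph $H/C$ obtained by contracting $C$ is bipartite and matching covered, with $A$ as one color class. Since $W_0$ is matching covered, so is $H$.

(1) *Every edge of $G$ incident with $A$ belongs to $H$.*

Otherwise some link of $H$ has an end in $A$, and hence both ends in $A$. But $H\setminus V(C)\setminus a$ has a perfect matching for every $a\in A$, by 2.1(iii). This contradicts 2.3, and proves (1).

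A *position* is a pair $(W,N)$, where $W$ is a model of Tent in $H$ with rim $C$, and $N$ is a perfect matching of $H\setminus V(W)$. In any position, $A\cap V(W)$ is the set of vertices owned by $a_1,a_2,a_3$.

A vertex $v\in V(H)-A$ *reaches* a branch vertex $\beta$ if there is an even $N$-alternating path in $H$ that starts at $v$ and meets $W$ only in its last vertex, which is owned by $\beta$. Since $H/C$ is bipartite, an alternating walk can always be shortened to such a path. By 2.1(iii), every vertex of $V(H)-A$ reaches at least one of $b_1,b_2,t_1,t_2,t_3$.

For $i\in\{1,2\}$ and $\{j,k,l\}=\{1,2,3\}$, let $D_{ij}$ be the odd circuit of $W$ representing $b_{3-i}a_kt_kt_la_l$. Deleting this circuit from Tent leaves the path $b_ia_jt_j$. Consequently $W\setminus V(D_{ij})\setminus z$ has a perfect matching for every $z$ owned by $b_i$ or $t_j$. It follows that $H\setminus V(D_{ij})\setminus v$ has one whenever $v$ reaches $b_i$ or $t_j$. From 2.3 we obtain the following.

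(2) *In any position, if one end of a link of $H$ reaches $b_i$, then the other end reaches $b_{3-i}$ and no other branch vertex.*

The next claim is the main step.

(3) *Let two links of $H$ have ends $u,v$ and $u',v'$. If $v$ and $v'$ both reach $b_2$ in some position, then $u=u'$.*

Suppose that $u\ne u'$. By (1), 2.1(ii) and Hall's theorem, $H\setminus\{u,u'\}$ has a matching $M$ with $|A|$ edges that covers $A$. Among the positions in which $v,v'$ reach $b_2$, choose $(W,N)$ with $E(W)\cup N\cup M$ minimal.

In $M\triangle N$ there are disjoint paths from $u$, from $u'$, and from each vertex of $A\cap V(W)$, to $V(W)-A$. (The first two may be trivial.) Let $R,R'$ be the paths from $u,u'$, and let $y,y'$ be their last vertices. By (2), both $y$ and $y'$ are owned by $b_1$.

Put $T=W[y,y']$. Counting as in 3.2, we find that one of the other paths, say $P$, joins some $x\in A\cap V(T)$ to some $w\notin V(T)$. By symmetry we may assume that $x$ lies on the segment $b_1a_1$, and that $y$ lies between $x$ and $a_1$. Then $y'$ does not lie between $x$ and $a_1$.

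If $w$ is not owned by $b_2$, then the paths by which $v,v'$ reach $b_2$ avoid $P$. Indeed, a path that met $P$ could be continued along $P$ to $w$. This would contradict (2), since $u$ and $u'$ reach $b_1$. We now distinguish three cases.

Suppose first that $w$ is owned by $b_1$. Reroute along $P$, and adjust $N$ by using edges of the deleted subpath. In the new position $v,v'$ still reach $b_2$. No edge has been added to $E(W)\cup N\cup M$, and the deleted edge at $x$ has left it, a contradiction.

Suppose next that $w$ is owned by $b_2$ or $t_1$. Let $D=D_{21}$, which passes through $b_1$. Take a perfect matching of $W\setminus V(D)\setminus w$. It matches the interior of the segment $b_1a_1$ to itself. Add $N$ to it, and switch along the alternating path that follows $P$ from $w$ to $x$, then the segment to $y$, and then $R$ to $u$. This gives a perfect matching of $H\setminus V(D)\setminus u$. Since $v$ reaches $b_2$, the graph $H\setminus V(D)\setminus v$ also has one, contrary to 2.3.

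Finally, by symmetry, suppose that $w$ is owned by $t_2$. Let $D$ be the circuit that runs along the segment from $x$ to $a_1$, along the leg to $t_1$, along the segment $t_1t_2$ and then $W[t_2,w]$ until it first meets $w$, and back to $x$ along $P$. These four parts are even, odd, odd and odd, so $D$ is odd.

We claim that $W\setminus V(D)\setminus z$ has a perfect matching for each $z\notin V(D)$ owned by $b_1$ or $b_2$. For $z=b_i$, take perfect matchings of the segments $b_{3-i}a_2$ and $a_3t_3$. The vertices not yet covered lie on subpaths of segments, each with an even number of vertices, and we match these subpaths. (If $t_2\notin V(D)$, it belongs to the subpath $W[t_2,w]\setminus w$.) For any other $z$ owned by $b_i$, switch along $W[b_i,z]$. This proves the claim.

Both $R'$ and the path by which $v'$ reaches $b_2$ avoid $D$. Hence $H\setminus V(D)\setminus u'$ and $H\setminus V(D)\setminus v'$ have perfect matchings, contrary to 2.3. This proves (3).

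Now fix a position $(W_0,N)$, and let $Y$ be the set of vertices that reach $b_1$ or $b_2$. It is stable in $H$.

(4) $|N_H(Y)|\le |Y|+1$.

Let $\Theta$ be the union of the six segments $b_ia_j$, and let $a\in N_H(Y)$. If $a\notin V(W_0)$, then $N$ matches $a$ to a vertex of $Y-V(\Theta)$. If $a\in V(W_0)-V(\Theta)$, then $a$ is internal to a leg, and a link of $W_0$ joins $a$ to a vertex owned by $b_1$ or $b_2$. Rerouting along this link shortens that leg, which is impossible. Since $|A\cap V(\Theta)|=|Y\cap V(\Theta)|+1$, this proves (4).

By (4) and 2.1(ii), some edge outside $H$ is incident with $Y$. So some link of $H$ has an end in $Y$. By (2), (3) and the symmetry between $b_1$ and $b_2$, all such links have the same two ends $p,q\in Y$, where $p$ reaches $b_1$ and $q$ reaches $b_2$.

(5) *Every such link is a single edge.*

Suppose that $P=p\,p_1\cdots p_{2k}\,q$ is such a link, with $k\ge1$. Apply 2.2 to $H\cup P$ and the set $\{p_1,p_3,\dots,p_{2k-1}\}$. We obtain a link $Q$ from some $p_i$, with $i$ odd, to a vertex $w\notin\{p,p_2,\dots,p_{2k}\}$.

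If $w\in V(H)-\{q\}$, then $Q$ followed by the subpath of $P$ from $p_i$ to $q$ is a link of $H$ with ends $w\neq p$ and $q$, a contradiction.

Otherwise $Q$ forms an odd circuit with an even subpath of $P\setminus p$, and the rest of $P\setminus p$ has a perfect matching. Together with $D_{21}$ and a perfect matching of $H\setminus V(D_{21})\setminus q$, these extend to an odd cover of $G$. This proves (5).

Thus $f=pq$ is the only edge outside $H$ that is incident with $Y$. So $Y$ is stable in $G'=G\setminus f$, and $N_{G'}(Y)=N_H(Y)$.

(6) *Every nonempty stable set $I$ of $G'$ satisfies $|N_{G'}(I)|>|I|$.*

Suppose not. By 2.1(ii), $I$ contains both $p$ and $q$. Every perfect matching of $G'$ matches $I$ onto $N_{G'}(I)$. Since $H$ is central and matching covered, every edge of $H$ incident with $I\cup N_{G'}(I)$ joins these two sets. But $H$ is connected, contains $p$, and is not bipartite. This proves (6).

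By (6), equality holds in (4). By (6) and 2.1(i), $G'\setminus v$ has a fractional perfect matching for every vertex $v$. Given an edge $uv$ of $G'$, average those of $G'\setminus u$ and $G'\setminus v$, and put weight $1/2$ on $uv$. The result is a fractional perfect matching of $G'$. Since $G'$ has no odd cover, $uv$ belongs to a perfect matching. So $G'$ is matching covered, and $f$ is a latch. □

## 5. Proof of the structure theorem

*Proof of 1.3.* Let $G$ be a solid brick with no Pfaffian orientation, and let $J$ be a graph contained in $G$ as in 1.2. Then $J$ has no odd cover.

If two vertices of opposite colors were replaced by triangles, then these two triangles and a perfect matching of the rest would form an odd cover of $J$.

Suppose next that $b_1$ and $b_2$ were replaced, and that no $a_j$ was. Lift the circuit $a_1b_2a_2b_3$ to $J$, using one edge of the triangle at $b_2$, and two edges of the triangle at $b_3$ if there is one. This circuit is odd. With the triangle at $b_1$ and the edge from $a_3$ to the triangle at $b_2$, it forms an odd cover.

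Thus $J$ is $K_{3,3}$ or Tent, and $G$ has a latch by 1.5 and 1.6. □

## 6. Large stable sets

A graph with an even number $n$ of vertices is *tame* if it has a stable set of size $n/2-1$. We shall see in Section 7 that odd covers of tame graphs can be found efficiently. The next lemma supplies the stable sets.

**6.1.** *Let $G$ be a solid brick, let $C$ be an odd circuit, and let $N$ be a matching of $G\setminus V(C)$ that covers all its vertices but one. Then $G\setminus V(C)$ has a stable set of size $|N|+1$.*

*Proof.* Let $s$ be the uncovered vertex. By comparing $N$ with a perfect matching of $G$ and switching along an alternating path, we may assume that $s$ has a neighbor on $C$.

The graph $G\setminus V(C)$ has no cover. So it has a stable set $S$ whose set $T$ of neighbors in that graph is smaller than $S$. Choose $S$ maximal. Then $s\in S$, and $N$ matches $T$ onto $S-\{s\}$. Let $R=V(G)-V(C)-S-T$. It suffices to show that $R$ is empty, so suppose that it is not.

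By the maximality of $S$, every nonempty stable set $I$ of $G[R]$ has more than $|I|$ neighbors in $R$. So $G[R]\setminus r$ has a cover for every $r\in R$.

The graph $G_1=G\setminus R$ has a perfect matching; write $v^*$ for the partner of $v$ in it. Let $\Omega$ be the set of vertices $v$ of $G_1$ such that $G_1\setminus v$ has a cover. Then $s\in\Omega$. Each such cover is odd, and so no vertex of $\Omega$ has a neighbor in $R$.

(1) *If $u$ is adjacent to $v\in\Omega$, then $u^*\in\Omega$.*

Otherwise, by 2.1(i), $G_1$ has a stable set $I$ whose neighbors are exactly the partners of its vertices, and include $u^*$. Then $u\in I$, and so $v$ is one of those neighbors. This contradicts $v\in\Omega$, and proves (1).

Let $\Omega_1=\{v\in\Omega:v^*\notin\Omega\}$. By (1), each neighbor $u$ of a vertex of $\Omega_1$ satisfies $u\notin\Omega$ and $u^*\in\Omega_1$. Hence $\Omega_1$ is stable and has at most $|\Omega_1|$ neighbors in $G$. By 2.1(ii) it is empty. Now (1) shows that no edge leaves $\Omega$, contrary to the connectivity of $G$. □

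For the rest of this section $G$ is a brick with a latch $f=pq$, and $Y$ is as in the definition of a latch. Put
$$Z=N_{G\setminus f}(Y),\qquad X=Y\cup Z,\qquad R=V(G)-X .$$
Then $|R|$ is odd. The edges between $Z$ and $R$ are called *spokes*; there are no other edges between $X$ and $R$.

**6.2.** *The set $Z$ is stable. If $c\in R$ is an end of a spoke, then $G[R]\setminus c$ has a perfect matching. For every $s\in Z$, the set $Y$ can be matched onto $Z-\{s\}$.*

*Proof.* Every perfect matching of $G\setminus f$ matches $Y$ into $Z$ and uses exactly one spoke. Since $G\setminus f$ is matching covered, the first two assertions follow.

If a nonempty set $Y'\subseteq Y$ had at most $|Y'|$ neighbors in $Z$, then $Y'$ and those neighbors would form a union of components of $G\setminus f$. This is impossible, and Hall's theorem gives the last assertion. □

We identify a cover with the function that is $2$ on its single edges, $1$ on its circuits, and $0$ elsewhere. A *partial cover* is a function $w$ from the edges incident with $X$ to $\{0,1,2\}$ that has total $2$ at every vertex of $X$ and satisfies $w(f)=1$. Its total on the spokes is
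$$2|Z|-(2|Y|-2)=4.$$

We call $w$ *closed* if $f$ lies in a circuit $C_w$ of $G[X]$ all of whose edges have $w=1$. Such a circuit is odd. Otherwise $w$ is *open*. Let $G_w$ be the spanning subgraph consisting of the support of $w$ and all edges of $G[R]$.

**6.3.** *If $G$ is solid, then $G\setminus f$ is tame, and $G_w$ is tame for every open partial cover $w$.*

*Proof.* For $r\in\{p,q\}$, call a two-element subset of $Z$ *$r$-good* if $Y-\{r\}$ can be matched onto its complement in $Z$. The $r$-good pairs are the bases of the dual of a transversal matroid, and by 6.2 this dual has no loops. Hence any vertex of $Z$ outside an $r$-good pair forms an $r$-good pair with one of its two members.

(1) *If $\{s,s'\}$ is both $p$-good and $q$-good, and $sc$ is a spoke, then $G[R]\setminus c$ has a stable set of size $(|R|-1)/2$.*

The two matchings give an even path from $p$ to $q$ in $G[X]\setminus\{s,s'\}$ whose complement in that graph has a perfect matching. Let $C$ be this path together with $f$. Add $sc$ and a perfect matching of $G[R]\setminus c$ to the matching, and apply 6.1. The resulting stable set contains one end of every edge of the matching. This proves (1).

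Let $w$ be a partial cover. Its support in the bipartite graph $G[X]\setminus f$ consists of even circuits, edges of weight two, and three paths. (A vertex of $Z$ with total $2$ on spokes counts as a trivial path.) The ends of these paths are $p$, $q$, and ends of spokes in the support.

If $w$ is closed, then one path joins $p$ to $q$. Choose an end of each of the other two. The pair so obtained satisfies the hypothesis of (1).

If $w$ is open, then there are paths from $p$ to some $s_p\in Z$ and from $q$ to some $s_q\in Z$. Let $s_0$ be an end of the third path. Then $\{s_0,s_p\}$ is $p$-good and $\{s_0,s_q\}$ is $q$-good. If neither pair has both properties, then $\{s_p,s_q\}$ has both, by the exchange property above.

So, by symmetry, in the open case we may apply (1) with $s=s_p$, where $s_pc$ is the unique spoke at $s_p$ in the support. Let $S$ be the resulting stable set, and let $P$ be the path from $p$ to $s_p$. Then
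$$S\cup (Y-V(P))\cup (Z\cap V(P))$$
is stable in $G_w$. Its size is $(|R|-1)/2+|Y|=|V(G)|/2-1$, and so $G_w$ is tame.

Finally, a partial cover exists: add a perfect matching containing $f$ to one avoiding $f$, and restrict. So (1) gives a stable set of $G[R]$ of size $(|R|-1)/2$. Its union with $Y$ shows that $G\setminus f$ is tame. □

## 7. An algorithm

We need the following theorem of Giannopoulou and Wiederrecht [7].

**7.1.** *The following can be decided in polynomial time. Given a bipartite graph with bipartition $(V_1,V_2)$ and distinct vertices $s_1,s_2\in V_1$ and $t_1,t_2\in V_2$, are there a perfect matching $M$ and disjoint paths $P_1,P_2$ such that each $P_i$ joins $s_i$ to $t_i$ and $M$ includes a perfect matching of its interior?*

**7.2.** ALGORITHM.

*Input. A graph $G$ with an even number of vertices.*

*Output. An odd cover of $G$, or a correct statement that there is none, or a correct statement that $G$ is not tame.*

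*Running time. Polynomial.*

*Description.* If $G$ has no perfect matching, then all its covers are odd, and we search for one by bipartite matching. So fix a perfect matching. A stable set of size $|V(G)|/2-1$ avoids one of its edges and contains one end of each of the others. We find such a set $A$, or conclude that $G$ is not tame, by solving one instance of 2-satisfiability for each choice of the avoided edge.

In any cover, the edges with both ends outside $A$ have total weight two. Every odd circuit uses such an edge, and an odd cover has at least two odd circuits. Let $F$ be the bipartite spanning subgraph formed by the edges incident with $A$. It follows that an odd cover exists if and only if, for some disjoint edges $z_1z_2$ and $z_3z_4$ outside $A$, the graph $F$ has disjoint paths from $z_1$ to $z_2$ and from $z_3$ to $z_4$ whose deletion leaves a graph with a perfect matching.

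To test this for a given pair of edges, attach a new vertex of degree one to each of $z_1,z_3$ in $F$, and attach new paths $z_2t_1t_1'$ and $z_4t_2t_2'$. The four pendant edges belong to every perfect matching. So our question is that of 7.1, with $s_1=z_1$ and $s_2=z_3$.

If an odd cover exists, we find one by deleting edges for as long as the answer remains positive.

**7.3.** ALGORITHM.

*Input. A brick $G$.*

*Output. A latch $f$ with a corresponding set $Y$, or a correct statement that there is no latch.*

*Running time. Polynomial.*

*Description.* For each edge $f=pq$ such that $G\setminus f$ is matching covered, take a perfect matching $M$ of $G\setminus f$. For each vertex $z$, compute the smallest set $Y'\supseteq\{p,q\}$ that contains the $M$-partner of every vertex other than $z$ that is adjacent in $G\setminus f$ to a member of $Y'$. Test whether $Y'$ is as required.

If $f$ is a latch with set $Y$, this succeeds when $z$ is the vertex of $Z$ that $M$ matches into $R$. For then $Y'\subseteq Y$ and $|N_{G\setminus f}(Y')|\le|Y'|+1$, and equality holds by 6.2.

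**7.4.** ALGORITHM.

*Input. A brick $G$, a latch $f$ and a corresponding set $Y$.*

*Output. A list of partial covers with the following property. If $G$ has an odd cover with no even circuit and with $f$ on a circuit, then some member of the list is the restriction of an odd cover of $G$.*

*Running time. Polynomial.*

*Description.* We list partial covers of two kinds.

First, for each assignment of weights $0,1,2$ to the spokes with total four, we list one partial cover that extends it, if there is one. This is a flow problem in the bipartite graph $G[X]\setminus f$.

Second, consider all quadruples of spokes $e_1,e_2,e_3,e_4$, with ends $s_1,s_2,s_3,s_4\in Z$, such that

- the spokes are distinct, except that possibly $e_3=e_4$; and
- $s_3=s_4$ only if $e_3=e_4$.

Form $G^*$ from $G[X]$ by adding three vertices $u,u',v$ and the edges $s_1u$, $uu'$, $u's_2$, $vs_3$, $vs_4$. (The last two coincide if $e_3=e_4$.) The set $Z$ shows that $G^*$ is tame, so we can apply 7.2.

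If we obtain an odd cover, then $f$ and $uu'$ lie on different odd circuits of it. Keep its weights on $G[X]$, and transfer the weights of $s_1u,u's_2,vs_3,vs_4$ to $e_1,e_2,e_3,e_4$. Add the resulting partial cover to the list.

To verify the required property, let $F$ be an odd cover as in the output specification. If $F$ has a circuit inside $R$, replace the restriction of $F$ by the listed partial cover of the first kind with the same weights on the spokes. The odd circuit inside $R$ is preserved.

Otherwise $F\cap G[R]$ consists of edges of weight two and of two paths $Q_1,Q_2$ that are attached to $Z$ by spokes. (The end of a spoke of weight two is a trivial path attached twice by that spoke.) Since $|R|$ is odd, we may assume that $Q_1$ is odd and $Q_2$ is even. Let $e_1,e_2$ be the spokes at the ends of $Q_1$, and let $e_3,e_4$ be those at the ends of $Q_2$. Since $F$ has no even circuit, this is one of our quadruples.

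Replacing $Q_1$ by $uu'$ and $Q_2$ by $v$ gives an odd cover of $G^*$. So the algorithm finds some odd cover of $G^*$. In it, substitute $Q_1$ for $uu'$. If $v$ is on a circuit, substitute $Q_2$ for $v$. If $v$ is on a single edge, use the corresponding spoke and a perfect matching of the rest of $Q_2$. Together with the single edges of $F$ inside $R$, this gives an odd cover of $G$ that extends a member of the list.

**7.5.** ALGORITHM.

*Input. A brick $G$.*

*Output. A correct statement of whether $G$ both is solid and has a Pfaffian orientation.*

*Running time. Polynomial.*

*Description.* By the algorithm of Vazirani and Yannakakis [18], find an orientation that is Pfaffian if any orientation of $G$ is. Let $S$ be its skew-symmetric adjacency matrix, and let $A$ be the adjacency matrix of $G$. We claim that the answer is positive if and only if $\det S=\operatorname{per}A$.

The nonzero terms of both expansions correspond to covers with a direction chosen on each circuit. In a term of $\det S$, a single edge contributes the factor $+1$. An even circuit contributes $+1$ exactly when it has an odd number of edges directed each way. The two directions of an odd circuit contribute opposite signs. So all terms equal $+1$ if and only if there is no odd cover and the orientation is Pfaffian. This proves the claim.

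The algorithm of [16] either signs the entries of $A$ so that the determinant equals $\operatorname{per}A$, or reports that this is impossible. In the first case we compare the two determinants. In the second case $\det S\ne\operatorname{per}A$, since $S$ is a signing of $A$.

The following algorithm proves 1.4.

**7.6.** ALGORITHM.

*Input. A graph.*

*Output. A correct statement of whether it is BvN.*

*Running time. Polynomial.*

*Description.* Reject if some edge belongs to a cover but to no perfect matching. Otherwise delete the edges that belong to no cover, and accept if no edge remains. Now every component is matching covered. Reject if the tight cut decomposition of some component has two or more bricks.

By 1.1 it remains to test each brick $G$ that we have found. We accept if all of them pass the following test.

1. Apply 7.5. If the answer is positive, then $G$ passes.
2. Otherwise apply 7.3, and reject if there is no latch. Let $f=pq$ be the latch found.
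3. Apply 7.2 to $G\setminus f$, and reject unless it states that there is no odd cover.
4. Compute the list of 7.4. For each closed member $w$, reject if $G\setminus V(C_w)$ has a cover. For each open member $w$, apply 7.2 to $G_w$, and reject unless it states that there is no odd cover.
5. Apply 7.6 to $G\setminus\{p,q\}$. The brick $G$ passes if that graph is accepted.

Suppose that $G$ is solid. It is not rejected in step 2, by 1.3, nor in steps 3 and 4, by 6.3. It is not rejected in step 5, since an odd cover of $G\setminus\{p,q\}$ would extend by $f$ to an odd cover of $G$.

Suppose that $G$ is not solid. Then it does not pass in step 1, and it has an odd cover $F$ with no even circuit. Assume that step 2 finds a latch $f$. If $f\notin E(F)$, then step 3 rejects. If $f$ lies on a circuit of $F$, then by 7.4 the algorithm rejects no later than step 4. If $f$ is a component of $F$, then $G\setminus\{p,q\}$ is not BvN, and the algorithm rejects no later than step 5.

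The bricks obtained from an $n$-vertex graph have at most $n$ vertices in total. Each leads to at most one recursive call, on a graph with two fewer vertices than that brick. Hence at most $n/2$ bricks are tested altogether, and the running time is polynomial.
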